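\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\top}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\MSEA}{\mathsf{MSE}_{\mathrm{AMP}}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimality of Approximate Message Passing\\ among subexponential-time Markov chains}
\author{Claude}
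\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether Markov chain Monte Carlo can be more accurate than Bayes Approximate Message Passing (AMP) in the spiked Wigner model, when the statistician is free to design the Gibbs measure. We consider all Gibbs measures with bounded spins and pairwise couplings proportional to the data. The state space, the regularizer, the spin dimension and the constant temperature are arbitrary. If the AMP fixed point is stable, we prove that every such measure has a well with escape time $e^{\Omega(n)}$ in which the error is at least that of AMP. Conversely, for priors with nonzero mean, Glauber dynamics on one such measure approaches the AMP error from every initial state in $O(n)$ updates. For these priors, the best error that such chains can guarantee from a worst-case start in subexponential time is therefore exactly the AMP error.

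The lower bound also holds for simulated tempering from a data-free start. At zero temperature, it gives an extensive energy barrier for maximum likelihood in the planted submatrix problem throughout the hard phase. The proof conditions on an AMP trajectory and compares the remaining spike with one that no test can reliably detect.
\end{abstract}

\tableofcontents

\section{Introduction}

Many high-dimensional estimation problems appear to have a \emph{hard phase}, in which the Bayes estimator is more accurate than any efficient algorithm. For a large family of models, the best efficient algorithm is believed to be Bayes AMP. The original reason for this belief is thermodynamic. AMP stops at a local minimum of a free energy, and a barrier proportional to the dimension separates this minimum from the Bayes-optimal one~\cite{LKZ17,GMZ22}. Local dynamics should then need exponential time to do better.

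The sharp rigorous evidence has come from other directions. AMP is optimal among first-order methods~\cite{CMW20,MWu24} and among low-degree polynomials~\cite{MW25,Li26}, up to degree $o(n)$ by recent work of Fu, Jones, Sohn and Wein~\cite{FJSW26}. These results do not cover a Markov chain that runs for a long time.

The thermodynamic argument also has a gap of its own. A barrier is a feature of one Gibbs measure, and the statistician may pick another by changing the temperature, changing the prior, coupling replicas, or adding variables. Such changes can remove barriers. For planted clique, the Metropolis process fails far into the easy regime~\cite{CMZ23}, while local dynamics for a relaxed Hamiltonian succeed down to cliques of size $O(\sqrt n)$~\cite{GJX23}. We show that the barrier at the AMP fixed point survives all such changes, in the following model.

\begin{definition}[Spiked Wigner model]
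Let $\pi$ be a fixed subgaussian distribution on $\R$ that is not a point mass, and let $\theta\sim\pi^{\otimes n}$. The observation is
\[
Y=\frac{\theta\theta^\T}{n}+W,
\]
where $W$ is an independent GOE matrix, with variance $1/n$ off the diagonal and $2/n$ on it. The \emph{error} of a symmetric matrix $B$ is $\ell(B):=n^{-2}\|B-\theta\theta^\T\|_F^2$.
\end{definition}

For $(\Theta,G)\sim\pi\otimes\cN(0,1)$, put $\mu:=\E\Theta$, $\lambda:=\E\Theta^2$ and
\[
\Phi(q):=\E\big[\E[\Theta\mid q\Theta+\sqrt q\,G]^2\big].
\]
The limiting error of Bayes AMP is~\cite{MV21,FJSW26}
\[
\MSEA:=\lambda^2-q_*^2,\qquad q_*:=\min\{q\ge0:\Phi(q)=q,\ \Phi'(q)\le1\}.
\]
For sparse priors this can be strictly larger than the Bayes error~\cite{BDM16,LM19}. The fixed point is \emph{stable} if $\Phi'(q_*)<1$, which holds for almost every rescaling of $\pi$~\cite[Appendix~D]{FJSW26}.

We now define the Gibbs measures and the chains that we allow.

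\begin{definition}[Landscape]
A \emph{landscape of strength $\beta$} consists of the following, none of which depends on $(\theta,Y)$:
\begin{itemize}[nosep]
\item a standard Borel probability space $(\cX,\nu)$ and a Markov kernel $\mathsf Q$ on $\cX$;
\item measurable \emph{spins} $u_i,w_i:\cX\to\R^r$ for $i\in[n]$, with $\|u_i(x)\|\le1$ and $\|w_i(x)\|\le\beta$;
\item a measurable \emph{read-out} $B(x)$, a symmetric $n\times n$ matrix with $\|B(x)\|_F\le\beta n$.
\end{itemize}
Its Hamiltonian and Gibbs measure are
\[
H_Y(x):=\sum_{i,j=1}^nY_{ij}\ip{u_i(x)}{w_j(x)},\qquad
\nu_Y(dx):=\frac{e^{H_Y(x)}}{Z(Y)}\,\nu(dx).
\]
\end{definition}

Only $\beta$ is held fixed as $n\to\infty$. The dimension $r$ is unrestricted, and $\nu$ need not be a product measure, symmetric, or efficiently computable. For a bounded prior, the posterior is the case $H_Y(x)=\frac12\ip{x}{Yx}$ and $\nu\propto e^{-\|x\|^4/4n}\pi^{\otimes n}$. Other examples at any constant temperature include mismatched priors, arbitrary nonconvex regularizers, and the TAP free energy. So do a fixed number of coupled replicas, Burer--Monteiro factorizations of any rank, and path-integral Monte Carlo with any number of time slices.

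\begin{definition}[Admissible chain]
A Markov kernel $\mathsf T$ on $\cX$ is \emph{$c$-local} if each of its moves $x\to x'$ satisfies $\frac1n\sum_i\|u_i(x)-u_i(x')\|\le c$. It is \emph{of Metropolis type} if $\mathsf T(x,\cdot)\le\mathsf Q(x,\cdot)+\delta_x$ for all $x$. A Markov chain is \emph{$c$-admissible} if each of its transition kernels preserves $\nu_Y$ and is either $c$-local or of Metropolis type.
\end{definition}

The kernels may depend on $Y$ in any way and need not be reversible. A local move may resample $cn/2$ spins at once, and a Metropolis move may jump arbitrarily far. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. The following hold as $n\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:lower} Suppose $\Phi'(q_*)<1$. For every $\beta$ there is $c=c(\pi,\beta,\eps)>0$ such that, for every sequence of landscapes of strength $\beta$, the following holds with probability $1-o(1)$. There are a set $A\subseteq\cX$ with $\nu_Y(A)>0$ and a convex set $\cC$ of matrices with
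\begin{equation}\label{eq:C}
\ell(B)\ge\MSEA-\eps\qquad\text{for all }B\in\cC,
\end{equation}
such that every $c$-admissible chain $(x_t)$ started from $\nu_Y(\,\cdot\mid A)$ satisfies
\begin{equation}\label{eq:trapped}
\Pr\big(B(x_t)\in\cC\text{ for all }t\le e^{cn}\big)\ge1-e^{-cn}.
\end{equation}
\item\label{it:upper} Suppose $\mu\ne0$. There are constants $\beta,C$ depending on $(\pi,\eps)$ and landscapes of strength $\beta$ for which the following holds with probability $1-o(1)$. The measure $\nu_Y$ is strongly log-concave, and its Glauber dynamics, from every initial state, satisfies
\[
\E\,\ell(B(x_t))\le\MSEA+\eps\qquad\text{for all }t\ge Cn.
\]
\end{enumerate}
The probability in \eqref{eq:trapped} and the expectation in \ref{it:upper} are over the chain only.
\end{theorem}

Since $\cC$ is convex, averaging along the trajectory does not help. Also, if the Gibbs average $\int B\,d\nu_Y$ has error at most $\MSEA-2\eps$, then it is at distance $\Omega(n)$ from $\cC$, and so every admissible chain has mixing time $e^{\Omega(n)}$. Thus a landscape can be more accurate than AMP, or it can mix in subexponential time, but it cannot do both.

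The initial law in \ref{it:lower} is chosen by the analyst. For simulated tempering we can use the natural data-free start instead.

\begin{theorem}[Simulated tempering]\label{thm:tempering}
Suppose $\Phi'(q_*)<1$, and fix $\beta,\eps>0$. There is $c>0$ for which the following holds. Take landscapes of strength $\beta$ indexed by $j=0,\dots,J$, where $J\le e^{cn}$ and landscape $0$ has $w\equiv0$. With probability $1-o(1)$ there is a convex set $\cC$ satisfying \eqref{eq:C}, such that \eqref{eq:trapped} holds for every $c$-local chain on the disjoint union of the state spaces that starts from $\nu^{(0)}$ and preserves a mixture $\sum_jp_j\nu_Y^{(j)}$ with $p_0\ge e^{-cn}$.
\end{theorem}

The weights $p_j$ may depend on $Y$, and the landscapes may interpolate in any parameter, not only the temperature.

Our last result concerns zero temperature, where the barrier is in the energy itself.

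\begin{theorem}[Energy barriers]\label{thm:zero}
Suppose $\Phi'(q_*)<1$, and fix $r\in\mathbb N$ and $\beta,\eps,\sigma>0$. There is $c>0$ for which the following holds. Let $\cX$ be a nonempty compact set of $n\times r$ matrices whose rows have norm at most $1$, let $V:\cX\to\R$ be continuous, and put
\[
\cE(x):=\tfrac12\ip{x}{Yx}+V(x)+\sigma\ip{\Gamma}{x},
\]
where $\Gamma\in\R^{n\times r}$ is an independent standard Gaussian matrix. With probability $1-o(1)$ there is $x^0\in\cX$ such that every finite sequence $x^0,x^1,\dots$ in $\cX$ with
\[
\|x^{j+1}-x^j\|_F\le c\sqrt n,\qquad \cE(x^j)\ge\cE(x^0)-cn\qquad\text{for all }j
\]
satisfies $\ell(\alpha x^j(x^j)^\T)\ge\MSEA-\eps$ for all $j$ and all $|\alpha|\le\beta$.

The same conclusion holds with $\sigma=0$ if $r=1$ and $\frac1n\sum_ix_i=\rho+o(1)$ uniformly on $\cX$, for a constant $\rho\ne0$.
\end{theorem}

The last sentence covers maximum likelihood for the planted submatrix problem, where $\pi$ is a scaled Bernoulli$(\rho)$ law and $\cX=\{x\in\{0,1\}^n:\sum_ix_i=\lfloor\rho n\rfloor\}$. It applies at every density and every signal strength at which the fixed point is stable.

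We note three limits of these results. We do not prove that plain Glauber dynamics from a data-free start enters the well $A$. Our constant $c$ in Theorem~\ref{thm:main} decreases with $\beta$. Finally, we do not prove \ref{it:upper} when $\mu=0$ and $\lambda>1$. (If $\mu=0$ and $\lambda\le1$, the zero read-out already attains $\MSEA$.) The lower bounds hold for every value of $\mu$.

\paragraph{Comparison with previous work.}
Bottleneck arguments for planted problems go back to Jerrum~\cite{Jer92}. Ben Arous, Wein and Zadik~\cite{BWZ23} found free energy wells in sparse PCA with sublinear sparsity, and Chen, Sheehan and Zadik~\cite{CSZ24} studied the low-temperature threshold in related sparse models. Gamarnik, Jagannath and Sen~\cite{GJS21} proved an overlap gap for the planted submatrix likelihood, at small density and in part of the hard phase. Theorem~\ref{thm:zero} gives a gap in the whole stable hard phase, for the overlap with the part of $\theta$ that AMP misses.

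Bandeira et al.~\cite{BEH22} derived barriers from low-degree testing bounds. Their Gibbs measures live on the support of the prior, and their range of signal strengths shrinks as the temperature falls. See~\cite{TWZ26} for a related link between the Franz--Parisi potential and low-degree estimation.

These barrier results concern particular Gibbs measures and do not identify the AMP error. Ours holds for all landscapes and is sharp. In this respect it is closer to the theorem of Celentano and Montanari~\cite{CM22} that convex penalties cannot improve on AMP in regression, but it needs no convexity. For the physics of Monte Carlo in the hard phase see~\cite{AFUZ19,AR23}, and for slow tempering in the mean-field Potts model see~\cite{BR04}.

Our proof does not use low-degree bounds or the Parisi formula. It combines three known tools: Gaussian conditioning on AMP followed by a second moment bound~\cite{Bol14,Bol19,DS19}, the undetectability of a subcritical Rademacher spike~\cite{ALR87,PWBM18}, and Lindeberg's replacement method~\cite{Cha06}. The new step is to use the undetectable spike to bound the response of an arbitrary Gibbs measure to the true one.

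\subsection{Background on AMP}

Assume here that $\mu\ne0$, and let $f_1,f_2,\dots$ be smooth, Lipschitz, strictly increasing functions, applied coordinatewise. AMP starts from $\hat\theta^{-1}=0$ and $\hat\theta^0=\mu\one$ and iterates
\begin{equation}\label{eq:amp}
\hat\theta^t=f_t\big(Y\hat\theta^{t-1}-o_{t-1}\hat\theta^{t-2}\big).
\end{equation}
The constants are given by $o_0=0$, $\alpha_1=\sigma_1^2=\mu^2$ and, with $X_t:=\alpha_t\Theta+\sigma_tG$,
\[
\alpha_{t+1}=\E[\Theta f_t(X_t)],\qquad\sigma_{t+1}^2=\E[f_t(X_t)^2],\qquad o_t=\E[f_t'(X_t)].
\]
\emph{State evolution}~\cite{BM11,FVRS22} says that for each fixed $t$, in probability,
\begin{equation}\label{eq:se}
\tfrac1n\ip{\theta}{\hat\theta^t}\to\alpha_{t+1},\qquad\tfrac1n\|\hat\theta^t\|^2\to\sigma_{t+1}^2.
\end{equation}
The sequence $q_1=\mu^2$, $q_{t+1}=\Phi(q_t)$ converges to $q_*$~\cite[Appendix~D]{FJSW26}. We use these facts only for the upper bound.

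We also use that, for any subgaussian prior, $\Phi$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$, with~\cite{GWSV11}
\begin{equation}\label{eq:deriv}
\Phi'(q)=\E\big[\Var(\Theta\mid q\Theta+\sqrt q\,G)^2\big].
\end{equation}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm and $\ip{\cdot}{\cdot}$ for the Euclidean or Frobenius inner product. For a measure $\nu$, we write $\nu(f):=\int f\,d\nu$. An event holds \emph{with high probability} if its probability is $1-o(1)$. The Hamiltonian is linear in its matrix argument, and Cauchy--Schwarz gives
\begin{equation}\label{eq:lip}
|H_S(x)|\le\beta n\|S\|_\op\qquad\text{for every symmetric }S.
\end{equation}

\section{Proof overview}

\subsection{Removing the spike}

We first condition on a long but bounded AMP trajectory, and let $m$ be the conditional mean of $\theta$. Up to an error of small operator norm,
\[
Y=Y^\circ+\frac{\xi\xi^\T}{n},\qquad\xi:=\theta-m,
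\]
where $Y^\circ$ is conditionally independent of $\xi$. The coordinates of $\xi$ are conditionally independent and centered, with variances $v_i$. By \eqref{eq:deriv}, stability of the fixed point becomes the inequality $\frac1n\sum_iv_i^2<1$.

To improve on AMP, a read-out must correlate with $\xi$. A sample from $\nu_{Y^\circ}$ does not. So it is enough to show that $\nu_{Y^\circ}$ survives as a metastable state when the spike is added back.

\subsection{Comparison with an undetectable spike}

Adding the spike reweights $\nu_{Y^\circ}$ by $e^{n\ip{a}{b}}$, where $a=\frac1n\sum_i\xi_iu_i$ and $b=\frac1n\sum_i\xi_iw_i$. At overlap $\tau$, the gain in energy is of order $\tau^2n$, and so is the cost of reaching that overlap under $\nu_{Y^\circ}$. The problem is to compare the two constants without knowing anything about $\nu_{Y^\circ}$, which may be a spin glass.

Replace $\xi_i$ by $\zeta_i=\pm\sqrt{v_i}$ with independent uniform signs. Since $\frac1n\sum_iv_i^2<1$, no test can reliably detect this spike, even if it is slightly amplified. The free energy of a landscape is one possible test, so it is unchanged to leading order. For $\zeta$, the cost therefore exceeds the gain by a margin of order $\tau^2n$.

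At overlap at most $\tau$, each coordinate of the spike acts through a field of size $O(\tau)$. Since $\xi_i$ and $\zeta_i$ have the same first two moments, exchanging them changes the restricted free energy by only $O(\tau^3n)$. For small $\tau$ the margin survives, and this is the barrier.

\subsection{Upper bound}

We give each AMP iterate its own layer of spins, and make each layer much colder than the next. A layer then responds to the previous ones as in \eqref{eq:amp} and hardly feels the later ones. This way of embedding a feed-forward computation in a symmetric energy appears in~\cite{XS03}.

\section{Lower bound}

Assume $\Phi'(q_*)<1$. We can then fix $\bar q>q_*$ with
\begin{equation}\label{eq:qbar}
\Phi(\bar q)<\bar q,\qquad\bar q^2\le q_*^2+\eps/2.
\end{equation}
Stability is used only through \eqref{eq:qbar}.

\subsection{Decomposition of the data}

\begin{lemma}\label{lem:decomp}
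There are $K<\infty$ and $\gamma\in(0,1)$, depending only on $(\pi,\bar q)$, such that for every $\delta>0$ there is $k\in\mathbb N$ with the following property. One can realize $(\theta,Y)$ together with a $\sigma$-algebra $\cG$ and a GOE matrix $\widetilde W$ independent of $(\cG,\theta)$, so that $m:=\E[\theta\mid\cG]$, $\xi:=\theta-m$ and $v_i:=\E[\xi_i^2\mid\cG]$ satisfy:
\begin{enumerate}[label=(\roman*)]
\item Given $\cG$, the $\xi_i$ are independent and centered, and $|\xi_i|\le K$.
\item With high probability, $\|m\|^2\le\bar qn$ and $\frac1n\sum_iv_i^2\le1-\gamma$.
\item With high probability, $\|Y-Y^\circ-\xi\xi^\T/n\|_\op\le\delta$. Here $Y^\circ=M+P\widetilde WP$, the symmetric matrix $M$ and the orthogonal projection $P$ are $\cG$-measurable, and $P$ has rank $n-k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a scalar recursion.} We reveal the large coordinates of $\theta$, which will make $\xi$ bounded. Put $S:=\Theta\one\{|\Theta|>L\}$ and
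\[
\Phi_L(s):=\E\big[\E[\Theta\mid S,\ s\Theta+\sqrt s\,G]^2\big].
\]
As $L\to\infty$, the inner conditional expectation converges almost surely to $\E[\Theta\mid s\Theta+\sqrt s\,G]$, and its square is uniformly integrable. So we can fix $L$ such that $\Phi_L(\bar q)<\bar q$ and $\pi$ conditioned on $[-L,L]$ is not a point mass. Applying \eqref{eq:deriv} to this conditioned law gives
\[
\Phi_L'(s)=\E\big[\Var(\Theta\mid S,\ s\Theta+\sqrt s\,G)^2\big]>0.
\]

By Sard's theorem, the map $s\mapsto s-\Phi_L(s)$ on $(0,\infty)$ has a regular value $h\in(0,\bar q-\Phi_L(\bar q))$. Set $s_0=h$ and $s_{t+1}=h+\Phi_L(s_t)$. This sequence is strictly increasing and stays below $\bar q$. Its limit satisfies $s_\infty-\Phi_L(s_\infty)=h$, whereas $s_t-\Phi_L(s_t)<h$ for all $t$. Hence $1-\Phi_L'(s_\infty)\ge0$, and the inequality is strict because $h$ is a regular value. Put
\[
2\gamma:=1-\Phi_L'(s_\infty),\qquad K:=2L,\qquad\omega_0:=\sqrt h,\qquad\omega_t:=\sqrt{s_t-s_{t-1}}\quad(t\ge1).
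\]

\emph{Step 2: the $\sigma$-algebra.} Let $g^0,\dots,g^k$ be independent standard Gaussian vectors, independent of $\theta$, and set $z^t:=\omega_t\theta+g^t$. Let $\cG_t$ be generated by $z^0,\dots,z^t$ and the variables $\theta_i\one\{|\theta_i|>L\}$, and take $\cG:=\cG_k$. The rows $(\theta_i,z_i^0,\dots,z_i^k)$ are i.i.d., so (i) holds.

Put $m^t:=\E[\theta\mid\cG_t]$ and $m^{-1}:=0$. The observations $z^0,\dots,z^t$ are equivalent to one Gaussian observation with signal-to-noise ratio $s_t$. Thus $\E(m_i^t)^2=\Phi_L(s_t)=s_{t+1}-h<\bar q$ and $\E v_i^2=\Phi_L'(s_k)$. For large $k$, the law of large numbers gives (ii).

For $t\ge1$, the martingale increments $d^t:=m^{t-1}-m^{t-2}$ satisfy
\[
\E[d_i^td_i^{t'}]=\omega_t^2\one\{t=t'\},\qquad\E[\theta_id_i^t]=\omega_t^2.
\]
Let $e_1,\dots,e_k$ be the Gram--Schmidt orthonormalization of $d^1,\dots,d^k$, completed by a fixed rule in case of linear dependence. Then $e_t$ is $\cG_{t-1}$-measurable. By the law of large numbers, in probability,
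\begin{equation}\label{eq:lln}
\Big\|e_t-\frac{d^t}{\omega_t\sqrt n}\Big\|\to0,\qquad\hat\omega_t:=\frac{\ip{\theta}{e_t}}{\sqrt n}\to\omega_t.
\end{equation}

\emph{Step 3: the noise.} Put $P_t:=I-\sum_{j\le t}e_je_j^\T$ and $P:=P_k$, and write $x\vee y:=xy^\T+yx^\T$. With $\widetilde W$ an independent GOE matrix, define
\begin{equation}\label{eq:lazy}
W:=\frac1{\sqrt n}\sum_{t=1}^k\Big(e_t\vee P_tg^t+\sqrt2\,\ip{e_t}{g^t}e_te_t^\T\Big)+P\widetilde WP.
\end{equation}
This is the usual lazy sampling of a Gaussian matrix (see e.g.~\cite{Lu21}). To check its law, let $W'$ be a fresh GOE matrix. Given $(\theta,g^0,\dots,g^{t-1})$, the matrix $P_{t-1}W'P_{t-1}$ has the independent blocks
\[
e_t^\T W'e_t\sim\cN(0,2/n),\qquad P_tW'e_t\sim\cN(0,P_t/n),\qquad P_tW'P_t.
\]
By backward induction on $t$, the terms of \eqref{eq:lazy} with index at least $t$, together with $P\widetilde WP$, sum to a matrix with the same conditional law as $P_{t-1}W'P_{t-1}$. For $t=1$, this says that $W$ is a GOE matrix independent of $\theta$.

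The spike has the matching expansion
\[
\frac{\theta\theta^\T}{n}=\sum_{t=1}^k\Big(\frac{\hat\omega_t}{\sqrt n}\,e_t\vee P_t\theta+\hat\omega_t^2e_te_t^\T\Big)+\frac{P\theta\theta^\T P}{n}.
\]
Set $M:=\sum_{t=1}^k(n^{-1/2}e_t\vee P_tz^t+\omega_t^2e_te_t^\T)$. Adding the two expansions and using \eqref{eq:lln}, we get $\|Y-Y^\circ-P\theta\theta^\T P/n\|_\op\to0$ in probability.

By \eqref{eq:lln} again, $P\theta$ is within $o(\sqrt n)$ of $\theta-m^{k-1}=\xi+d^{k+1}$, in probability. The norm in (iii) is therefore at most $2K\omega_{k+1}+\omega_{k+1}^2+o(1)$ with high probability. This is below $\delta$ for large $k$.
\end{proof}

The next lemma shows that an estimator must correlate with $\xi$ in order to improve on AMP.

\begin{lemma}\label{lem:error}
Let $\cC_\tau:=\{B=B^\T:\|B\xi\|\le\tau n^{3/2}\}$. If $\tau$ is small enough in terms of $(\pi,\bar q,\eps)$, then with high probability the convex set $\cC_\tau$ satisfies \eqref{eq:C}.
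\end{lemma}

\begin{proof}
For symmetric $B$ we have $\ip{B}{\theta\theta^\T-mm^\T}=\ip{B\xi}{\theta+m}$. Hence
\[
\|B-\theta\theta^\T\|_F^2=\|B-mm^\T\|_F^2+\|\theta\|^4-\|m\|^4-2\ip{B\xi}{\theta+m}.
\]
With high probability this gives $\ell(B)\ge\lambda^2-\bar q^2-2\tau(\sqrt\lambda+\sqrt{\bar q})-o(1)$ on $\cC_\tau$. Now use \eqref{eq:qbar}.
\end{proof}

For the rest of this section we condition on $\cG$ and assume that the bounds in Lemma~\ref{lem:decomp}(ii) hold. Then $\xi$ and $Y^\circ$ are independent. Constants $C$ may change from line to line. They depend on $K,\gamma,\beta$ (and on $r,\sigma$ in Section~\ref{sec:zero}), but not on $\tau$, $\delta$, $k$ or the landscape. Terms $o(n)$ may depend on $\tau$ and $k$.

\subsection{The undetectable spike}

Let $\zeta_i=\pm\sqrt{v_i}$ with independent uniform signs, independent of everything else. Put $p:=1+\gamma/4$, so that $p^2(1-\gamma)\le1-\gamma/2$.

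\begin{lemma}\label{lem:undetectable}
If a function $F$ on symmetric matrices satisfies $|F(S)-F(S')|\le Cn\|S-S'\|_\op$, then
\[
\E F\big(Y^\circ+p\,\zeta\zeta^\T/n\big)=\E F(Y^\circ)+o(n),
\]
uniformly in $F$.
\end{lemma}

\begin{proof}
The matrix $\widetilde W$ is $\sqrt{2/n}$ times a standard Gaussian vector in the space of symmetric matrices. Let $\mathcal L$ be the density of $\widetilde W+p\zeta\zeta^\T/n$ with respect to the law of $\widetilde W$, and let $\zeta'$ be an independent copy of $\zeta$. With $G\sim\cN(0,1)$,
\[
\E\mathcal L(\widetilde W)^2=\E\exp\Big(\frac{p^2\ip{\zeta}{\zeta'}^2}{2n}\Big)
=\E\prod_i\cosh\Big(\frac{pGv_i}{\sqrt n}\Big)
\le\E e^{(1-\gamma/2)G^2/2}=\sqrt{2/\gamma}.
\]
The function $f(U):=F(M+PUP)$ is $Cn$-Lipschitz in Frobenius norm. So $\Var f(\widetilde W)\le2C^2n$ by the Gaussian Poincar\'e inequality. By Cauchy--Schwarz,
\[
\big|\E f(\widetilde W+p\zeta\zeta^\T/n)-\E f(\widetilde W)\big|\le\big(\E\mathcal L(\widetilde W)^2\cdot\Var f(\widetilde W)\big)^{1/2}=O(\sqrt n).
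\]
It remains to remove the projections from the spike. We have $\|P\zeta\zeta^\T P-\zeta\zeta^\T\|_\op\le2K\sqrt n\,\|(I-P)\zeta\|$ and $\E\|(I-P)\zeta\|^2\le kK^2$. So removing them changes the expectation by $O(\sqrt{kn})$.
\end{proof}

We also need a dimension-free tail bound. Put $\kappa_0:=1/(4K^2(1+\beta^2))$.

\begin{lemma}\label{lem:subg}
Let $y_1,\dots,y_n$ be fixed vectors in a Euclidean space, with $\sum_i\|y_i\|^2\le(1+\beta^2)n$. Then
\[
\E\exp\Big(\kappa_0n\Big\|\frac1n\sum_i\xi_iy_i\Big\|^2\Big)\le2,
\]
and the same holds with $\zeta$ in place of $\xi$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector and $\Sigma:=\frac1n\sum_iy_iy_i^\T$. The left side equals $\E\exp(\sqrt{2\kappa_0/n}\sum_i\xi_i\ip{g}{y_i})$. By Hoeffding's lemma, this is at most
\[
\E e^{\kappa_0K^2\ip{g}{\Sigma g}}=\det(I-2\kappa_0K^2\Sigma)^{-1/2}\le(1-2\kappa_0K^2\operatorname{tr}\Sigma)^{-1/2}\le\sqrt2.\qedhere
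\]
\end{proof}

\subsection{Construction of the well}

Fix a landscape and $\tau\in(0,1)$, and take $\delta=\tau^3$ in Lemma~\ref{lem:decomp}. Define
\[
a(x):=\frac1n\sum_i\xi_iu_i(x),\qquad b(x):=\frac1n\sum_i\xi_iw_i(x),\qquad R(x):=\|a(x)\|^2+\|b(x)\|^2,
\]
so that $H_{\xi\xi^\T/n}=n\ip{a}{b}$. The well is
\[
A:=\{x\in\cX:\|a(x)\|\le\tau\}.
\]
Write $\nu^\circ:=\nu_{Y^\circ}$ and $\nu^A:=\nu_Y(\,\cdot\mid A)$. The following is our key estimate. Its point is that the exponent is cubic in $\tau$, while the boundary of $A$ has $\nu^\circ$-measure $e^{-\Omega(\tau^2n)}$.

\begin{proposition}\label{prop:well}
There is $c'>0$, independent of the landscape, such that for large $n$ the following holds outside an event of conditional probability $e^{-c'n}$. If the bound in Lemma~\ref{lem:decomp}(iii) holds, then $\nu_Y(A)>0$, and every measurable $\varphi:\cX\to[0,1]$ satisfies
\[
\nu^A(\varphi)\le e^{-\tau^3n}+e^{C\tau^3n}\,\nu^\circ(\varphi).
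\]
\end{proposition}

\begin{proof}
Put $\kappa:=\kappa_0(1-1/p)$ and $\tau_1:=p\tau/\kappa_0$. Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Define
\[
\psi(a,b):=\chi(R/\tau_1^2)\,\big(\ip{a}{b}+\kappa R\big),\qquad
\Lambda(\xi):=\log\nu^\circ\big(e^{n\psi(a,b)}\big).
\]
We regard $\Lambda$ as a function on all of $\R^n$.

\emph{Step 1: the bound for $\zeta$.} In this step $a,b,R$ are computed from $\zeta$. Let $X:=\nu^\circ(e^{n\ip{a}{b}+\kappa nR})$. H\"older's inequality gives
\[
\log X\le\frac1p\log\frac{Z(Y^\circ+p\zeta\zeta^\T/n)}{Z(Y^\circ)}+\Big(1-\frac1p\Big)\log\nu^\circ\big(e^{\kappa_0nR}\big).
\]
By \eqref{eq:lip}, Lemma~\ref{lem:undetectable} applies to $\log Z$, so the first term has expectation $o(n)$. The second has expectation at most $\log2$, by Jensen's inequality and Lemma~\ref{lem:subg}. Thus $\E\log X\le o(n)$.

In the other direction, Jensen's inequality gives $\log X\ge-n\nu^\circ(R)$, and $\E[n\nu^\circ(R)]\le C$. Hence $\E(\log X)_+=o(n)$. Since $0\le\chi\le1$, we have $e^{\Lambda(\zeta)}\le1+X$. We conclude that
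\[
\E\Lambda(\zeta)\le o(n).
\]

\emph{Step 2: replacing $\zeta$ by $\xi$.} We can write $\psi(y)=\tau_1^2\psi_1(y/\tau_1)$, where the first three derivatives of $\psi_1$ are bounded in operator norm, uniformly in $r$. The pair $(a,b)$ is linear in $\xi_i$, with slope of norm at most $C/n$. So the derivatives $D_j:=\partial_{\xi_i}^j(n\psi)$ satisfy
\[
|D_1|\le C\tau,\qquad|D_2|\le C/n,\qquad|D_3|\le C/(\tau n^2)
\]
for all $x$ and $\xi$.

Under the probability measure proportional to $e^{n\psi}\nu^\circ$, the derivative $\partial_{\xi_i}^3\Lambda$ is the third cumulant of $D_1$, plus three times the covariance of $D_1$ and $D_2$, plus the mean of $D_3$. Hence $|\partial_{\xi_i}^3\Lambda|\le C\tau^3$ for large $n$.

The variables $\xi_i$ and $\zeta_i$ are bounded by $K$ and have the same first two moments. Replace them one at a time and use Taylor's theorem at each step. This gives $|\E\Lambda(\xi)-\E\Lambda(\zeta)|\le C\tau^3n$, and so $\E\Lambda(\xi)\le C\tau^3n$.

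\emph{Step 3: concentration.} Changing one $\xi_i$ changes $\Lambda$ by at most $C\tau$. By \eqref{eq:lip}, $\Lambda$ is also $2\beta n$-Lipschitz in $\widetilde W$ in Frobenius norm. McDiarmid's inequality and Gaussian concentration give the first of the following bounds, and Lemma~\ref{lem:subg} with Markov's inequality gives the other two:
\begin{equation}\label{eq:three}
\Lambda(\xi)\le C\tau^3n,\qquad\nu^\circ\big(e^{\kappa_0nR}\big)\le e^{\tau^3n},\qquad\nu^\circ(R\le\tau^3)\ge\tfrac12.
\end{equation}
All three hold outside an event of probability $e^{-c'n}$.

\emph{Step 4: removing the cutoff.} Let $x\in A$. If $R\le\tau_1^2$, then $\ip{a}{b}+\kappa R=\psi$. Otherwise $\ip{a}{b}\le\tau\sqrt R\le(\tau/\tau_1)R=(\kappa_0-\kappa)R$. Therefore \eqref{eq:three} gives
\begin{equation}\label{eq:tilt}
\nu^\circ\big(\one_Ae^{n\ip{a}{b}+\kappa nR}\big)\le e^{\Lambda(\xi)}+\nu^\circ\big(e^{\kappa_0nR}\big)\le e^{C\tau^3n}.
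\end{equation}

By Lemma~\ref{lem:decomp}(iii) and \eqref{eq:lip}, we have $|H_Y-H_{Y^\circ}-n\ip{a}{b}|\le\beta\tau^3n$ on $\cX$. The set $\{R\le\tau^3\}$ lies in $A$, has $\nu^\circ$-measure at least $\frac12$, and has $\ip{a}{b}\ge-\tau^3$ throughout. So $\nu_Y(A)>0$ and
\begin{equation}\label{eq:density}
\frac{d\nu^A}{d\nu^\circ}\le e^{C\tau^3n}\,\one_A\,e^{n\ip{a}{b}}.
\end{equation}

Combining \eqref{eq:tilt} and \eqref{eq:density} gives $\nu^A(e^{\kappa nR})\le e^{C\tau^3n}$. By Markov's inequality, $\nu^A(R>C_1\tau^3)\le e^{-\tau^3n}$ for $C_1=(C+1)/\kappa$. On $\{R\le C_1\tau^3\}$, the density \eqref{eq:density} is at most $e^{(C+C_1)\tau^3n}$. Splitting $\nu^A(\varphi)$ over these two sets proves the proposition.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main}(a) and Theorem~\ref{thm:tempering}}

Define the function
\[
\varphi(x):=\one\{\|a(x)\|\ge\tau/2\}+\one\{B(x)\notin\cC_\tau\}+\mathsf Q(x,A^c).
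\]
For fixed $x$, apply Lemma~\ref{lem:subg} three times: with $y_i=u_i(x)$, with $y_i$ the $i$th column of $B(x)/\sqrt n$, and with $y_i=u_i(x')$ for $x'\sim\mathsf Q(x,\cdot)$. This gives $\E_\xi\varphi(x)\le6e^{-\kappa_0\tau^2n/4}$. Since $\nu^\circ$ is independent of $\xi$, Markov's inequality shows that
\begin{equation}\label{eq:null}
\nu^\circ(\varphi)\le e^{-\kappa_0\tau^2n/8}
\end{equation}
outside an event of exponentially small probability.

Now fix $\tau$ small enough that Lemma~\ref{lem:error} applies and $(C+1)\tau\le\kappa_0/8$, where $C$ is the constant in Proposition~\ref{prop:well}. Applying that proposition to $\varphi/3$ gives
\begin{equation}\label{eq:small}
\nu^A(\varphi)\le4e^{-\tau^3n}.
\end{equation}
Take $\cC:=\cC_\tau$ and $c\le\min\{\tau/(2K),\tau^3/4\}$. A $c$-local move then changes $a(x)$ by at most $\tau/2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
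For both types of kernel, $\mathsf T(x,A^c)+\one\{B(x)\notin\cC\}\le\varphi(x)$ for all $x\in A$. Start the chain from $\nu^A$ and kill it when it leaves $A$. Each kernel preserves $\nu_Y$, so by induction the sub-probability law of the killed chain is at most $\nu^A$ at every time. The probability that the chain leaves $A$, or has a read-out outside $\cC$, by time $e^{cn}$ is therefore at most $(e^{cn}+1)\nu^A(\varphi)$. By \eqref{eq:small}, this is at most $e^{-cn}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tempering}]
The events in Lemmas~\ref{lem:decomp} and~\ref{lem:error} do not involve the landscape, and the other failure probabilities are exponentially small. After decreasing $c$, a union bound shows that with high probability \eqref{eq:null} and \eqref{eq:small} hold for all $J+1$ landscapes.

Let $\mathcal B$ be the set of states with $\|a\|\le\tau$ for which either $\|a\|\ge\tau/2$ or $B\notin\cC$. By \eqref{eq:small}, $\nu_Y^{(j)}(\mathcal B)\le4e^{-\tau^3n}$ for every $j$. The initial law $\nu^{(0)}=\nu_Y^{(0)}$ is at most $e^{cn}$ times the invariant mixture, and so is the law at every later time. Hence the chain visits $\mathcal B$ by time $e^{cn}$ with probability at most $8e^{(2c-\tau^3)n}$.

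By \eqref{eq:null} for landscape $0$, the initial state has $\|a\|<\tau/2$ except with probability $e^{-\tau^3n}$. A $c$-local chain that starts there and avoids $\mathcal B$ keeps $\|a\|<\tau/2$ and $B\in\cC$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}\label{sec:zero}

At zero temperature, the field $\Gamma$ supplies the smoothness needed for the replacement step. Again take $\delta=\tau^3$, and put $a(x):=x^\T\xi/n\in\R^r$. For $h\in\R^{n\times r}$, define
\[
F(h):=\max_{x\in\cX}\big\{\tfrac12\ip{x}{Y^\circ x}+V(x)+\ip{\sigma\Gamma+h}{x}\big\}.
\]

\paragraph{Response to a small field.}
For $y\in\R^r$ we have
\[
\ip{\zeta y^\T}{x}\le\frac{p}{2n}\|x^\T\zeta\|^2+\frac{n}{2p}\|y\|^2.
\]
The first term on the right is the effect of adding $p\zeta\zeta^\T/n$ to $Y^\circ$. Lemma~\ref{lem:undetectable}, applied for each fixed $\Gamma$, therefore gives
\[
\E F(\zeta y^\T)\le\E F(0)+\frac{n}{2p}\|y\|^2+o(n).
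\]

The function $F$ is $1$-Lipschitz in the $i$th row of $h$. After averaging over the $i$th row of $\Gamma$, its third derivative in that row is bounded by $C$, as one sees by placing two derivatives on the Gaussian density. Replacing $\zeta_i$ by $\xi_i$ one at a time thus changes the expectation by at most $C\|y\|^3n$ in total.

By the Efron--Stein and Gaussian Poincar\'e inequalities, $F(\xi y^\T)$ has variance $O(n)$. It is also $Kn$-Lipschitz in $y$, and $r$ is fixed. Using a finite net, we conclude that with high probability
\begin{equation}\label{eq:response}
F(\xi y^\T)\le F(0)+\frac{n}{2p}\|y\|^2+C\tau^3n\qquad\text{for all }\|y\|\le2\tau.
\end{equation}

\paragraph{The barrier.}
Suppose $\tau\le\|a(x)\|\le2\tau$, and take $y=a(x)$. Then $\ip{\xi y^\T}{x}=n\|y\|^2$, while the spike $\xi\xi^\T/n$ contributes $\frac n2\|y\|^2$ to $\cE(x)$. By Lemma~\ref{lem:decomp}(iii) and \eqref{eq:response},
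\[
\cE(x)\le F(\xi y^\T)-\frac n2\|y\|^2+\tau^3n\le F(0)-\frac n2\Big(1-\frac1p\Big)\tau^2+C\tau^3n.
\]
Let $x^0$ attain $F(0)$, chosen as a measurable function of $(Y^\circ,\Gamma)$. Then $\cE(x^0)\ge F(0)-\tau^3n$. Also $a(x^0)\to0$ in probability, since $x^0$ is independent of $\xi$.

Choose $\tau$ small, and then $c$ small. Every $x$ with $\tau\le\|a(x)\|\le2\tau$ then has $\cE(x)<\cE(x^0)-cn$, and a step of length $c\sqrt n$ changes $a$ by at most $Kc\le\tau$. So a sequence as in the theorem keeps $\|a(x^j)\|<\tau$. It follows that $\alpha x^j(x^j)^\T\in\cC_{\beta\tau}$, and Lemma~\ref{lem:error} completes the proof for $\sigma>0$.

\paragraph{The case $\sigma=0$.}
Write $W=\sqrt{1-\eta}\,W_1+\sqrt\eta\,W_2$ with independent GOE matrices. Expand $W_2$ as in \eqref{eq:lazy} along the single direction $e_1=\one/\sqrt n$. With high probability, uniformly on $\cX$,
\[
\tfrac12\ip{x}{W_2x}=\rho\ip{g}{x}+V_2(x)+o(n),
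\]
where $g$ is standard Gaussian and the quadratic form $V_2$ is independent of $g$.

Condition on $V_2$. Up to $o(n)$, the function $\cE/\sqrt{1-\eta}$ has the form already treated. Its signal is $t\theta$ with $t:=(1-\eta)^{-1/4}$, its noise is $W_1$, and its field has strength $|\rho|\sqrt{\eta/(1-\eta)}>0$. The rescaled prior has state evolution map $q\mapsto t^2\Phi(t^2q)$, which is below the diagonal at $\bar q$ for small $\eta$.

The argument above is uniform in $V$. Applied with $2\beta$ in place of $\beta$, it bounds the error of $t^2B$ for the signal $t\theta$ below by $t^4\lambda^2-\bar q^2-\eps/2$, where $B=\alpha x^j(x^j)^\T$. Dividing by $t^4\ge1$ gives $\ell(B)\ge\MSEA-\eps$. Decreasing $c$ absorbs the $o(n)$ term.\qed

\section{Upper bound}

We prove Theorem~\ref{thm:main}(b). Assume $\mu\ne0$.

\subsection{Constructing the landscape}

Choose $D$ with $q_{D+1}^2\ge q_*^2-\eps/4$. When $\alpha_t>0$, the posterior mean $\E[\Theta\mid X_t]$ is a nondecreasing function of $X_t$. By truncating it, mollifying, and adding a small multiple of $\tanh$, we can approximate it in $L^2$ by a function $f_t$ that is smooth, bounded, Lipschitz and strictly increasing. This makes $\alpha_{t+1}$ and $\sigma_{t+1}^2$ as close as we wish to $\Phi(\alpha_t^2/\sigma_t^2)>0$.

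By continuity of $\Phi$, we can thus choose $f_1,\dots,f_D$ so that $\alpha_{D+1}$ and $\sigma_{D+1}^2$ are both close to $q_{D+1}$. By \eqref{eq:se}, with high probability
\begin{equation}\label{eq:amperror}
\ell\big(\hat\theta^D(\hat\theta^D)^\T\big)=\lambda^2-2\alpha_{D+1}^2+\sigma_{D+1}^4+o(1)\le\MSEA+\eps/2.
\end{equation}

Let $L$ bound the Lipschitz constants of the $f_t$. The range $I_t$ of $f_t$ is a bounded open interval. Define $U_t$ on $I_t$ by $U_t'=f_t^{-1}$, so that $U_t$ is $(1/L)$-strongly convex.

A state is $x=(x^1,\dots,x^D)$ with $x^t\in I_t^n$. Set $x^0=\mu\one$ and $x^{-1}=x^{D+1}=x^{D+2}=0$. For a large constant $N$, let $\nu_Y$ have Lebesgue density proportional to
\[
\exp\bigg(\sum_{t=1}^DN^{D+1-t}\Big[\ip{x^t}{Yx^{t-1}-o_{t-1}x^{t-2}}-\sum_iU_t(x_i^t)\Big]\bigg),
\]
and take $B(x):=x^D(x^D)^\T$. The terms containing $Y$ are pairwise couplings between bounded spins, and the other terms define $\nu$. So this is a landscape whose strength does not depend on $n$. Its Glauber dynamics resamples one of the $Dn$ coordinates, chosen uniformly, from its conditional law. For every $c>0$, this chain is $c$-local once $n$ is large.

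\subsection{Completing the proof}

Work on the high-probability event that \eqref{eq:amperror} holds, $\|\theta\|^2\le2\lambda n$, and $\|Y\|_\op\le2\lambda+3$. Constants $C,C_t$ below do not depend on $N$.

In the variables $N^{(D+1-t)/2}x^t$, the single-site potentials are $(1/L)$-strongly convex, and the bilinear terms have operator norm at most $CN^{-1/2}$. So $\nu_Y$ is strongly log-concave for large $N$.

The conditional density of $x_i^t$ is proportional to $\exp(N^{D+1-t}(h_i^ty-U_t(y)))$, where
\[
h^t=Yx^{t-1}-o_{t-1}x^{t-2}+N^{-1}Yx^{t+1}-N^{-2}o_{t+1}x^{t+2}.
\]
Its mode is $f_t(h_i^t)$, and it is $(N/L)$-strongly log-concave. Integration by parts shows that its mean squared distance from the mode is at most $L/N$.

Let $\Delta_t(s):=\frac1n\E\|x^t-\hat\theta^t\|^2$ after $s$ updates, so that $\Delta_0=\Delta_{-1}=0$. All coordinates are bounded. Hence $\Delta_t(s)\le C$, and the last two terms of $h^t$ have norm at most $C\sqrt n/N$. Comparing $f_t(h^t)$ with \eqref{eq:amp} gives
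\[
\Delta_t(s+1)\le\Big(1-\frac1{Dn}\Big)\Delta_t(s)+\frac{C}{Dn}\Big(\Delta_{t-1}(s)+\Delta_{t-2}(s)+\frac1N\Big).
\]
By induction on $t$, we have $\Delta_t(s)\le C_t/N$ for all $s\ge t\lceil Dn\log N\rceil$, whatever the initial state. Finally,
\[
\big|\ell(B(x))-\ell(\hat\theta^D(\hat\theta^D)^\T)\big|\le C\,\|x^D-\hat\theta^D\|/\sqrt n.
\]
Taking $N$ large and using \eqref{eq:amperror} proves Theorem~\ref{thm:main}(b).\qed

\end{document}
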